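\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ord}{\operatorname{ord}}

\title[Equidistribution of rational curves]{Equidistribution of rational curves on families of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Yau--Zaslow formula gives the number $N_m$ of rational curves in the linear system $|mL|$ on a polarized K3 surface. We determine how these curves are distributed as the surface varies. They sweep out a divisor in the universal K3 surface, and we prove that this divisor, divided by $N_m\,m\log m$, converges as a current to an explicit multiple of the Hodge form of the moduli space. The same holds for arbitrary Picard number, and for every non-isotrivial family over a curve with finite local monodromy. In particular, the average height of the rational curves on the generic fiber of such a family grows like the logarithm of their degree. We also show that every connected component of the space of genus zero stable maps to a K3 surface contributes a nonnegative number to the Yau--Zaslow count.
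\end{abstract}

\maketitle

\section{Introduction}

We work over $\bbc$. Let $S$ be a projective K3 surface, and write
\[
\sum_{h\geq -1}c(h)q^{h}=\frac{1}{q\prod_{n\geq 1}(1-q^{n})^{24}}.
\]
By \cite{YZ96} and \cite{Bea99}, a linear system $|\beta|$ all of whose members are integral contains $c(\beta^2/2)$ rational curves, where a curve $C$ is weighted by the Euler characteristic $e(\overline{JC})$ of its compactified Jacobian. Zhan \cite{Zha21} refined this number to a representation when a finite group acts on $S$. For an arbitrary effective class $\beta\neq0$, the count is defined by the reduced virtual class of the space $\Mbar_0(S,\beta)$ of genus zero stable maps. By \cite{KMPS10} it equals
\begin{equation}\label{YZ}
N(\beta)=\sum_{k|\beta}k^{-3}\,c\bigl(\beta^{2}/2k^{2}\bigr).
\end{equation}

This paper asks where these curves are. The evaluation map pushes the reduced class of $\Mbar_{0,1}(S,\beta)$ to a $\bbq$-divisor $Z_\beta$ on $S$. It has class $N(\beta)\beta$, and its components are rational curves. If the members of $|\beta|$ are integral, then $Z_\beta=\sum_C e(\overline{JC})\,C$ by \cite{FGS99}. Now let $\pi\colon X\to B$ be a projective morphism of smooth varieties whose generic fiber is a K3 surface, and let $\beta$ be an ample class on the generic fiber. We write $D_\beta\subset X$ for the closure of $Z_\beta$. It is the divisor swept out by the rational curves counted in \eqref{YZ}.

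The \emph{Hodge form}, or Weil--Petersson form, of the family is
\[
\lambda=-\frac{i}{2\pi}\,\partial\bar\partial\log\int_{X_t}\omega_t\wedge\bar\omega_t ,
\]
where $\omega_t$ is a nonzero holomorphic $2$-form on $X_t$ depending holomorphically on $t$. It is a semipositive $(1,1)$-form on the locus of smooth fibers, and it is nonzero unless the family is isotrivial.

\begin{defn}
A sequence of ample classes $\beta$ on the generic fiber is \emph{admissible} if $\beta^2\to\infty$ and $\beta/\sqrt{\beta^2}$ stays in a compact subset of the ample cone. If $\beta^2=2g-2$, we put
\[
a(\beta)=\frac{\sqrt g\,\log g}{2\pi}\,N(\beta).
\]
\end{defn}

The multiples $mL$ of an ample class form an admissible sequence. Our main theorem has two versions, according to the dimension of the base.

\begin{thm}\label{curve}
Let $\pi\colon X\to T$ be a morphism from a smooth projective threefold to a smooth projective curve. Assume that the generic fiber is a non-isotrivial K3 surface, and that the local monodromies on $H^2$ have finite order. Then along every admissible sequence
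\[
\frac{[D_\beta]}{a(\beta)}\longrightarrow \pi^*\lambda
\]
as currents on $X$. That is, for every continuous $(2,2)$-form $\Phi$ on $X$,
\[
\frac{1}{a(\beta)}\int_{D_\beta}\Phi\longrightarrow\int_T\Bigl(\int_{X_t}\Phi\Bigr)\lambda .
\]
\end{thm}

\begin{thm}\label{universal}
Let $\pi\colon X\to B$ be a smooth projective family of K3 surfaces over a smooth quasi-projective variety of dimension at least $3$, whose period map has finite fibers. Then $[D_\beta]/a(\beta)\to\pi^*\lambda$ as currents on $X$, along every admissible sequence.
\end{thm}

Theorem \ref{universal} applies to the universal polarized K3 surface of any degree (with a level structure) and the classes $mL$. The limit is constant along the fibers. Thus, as the surface varies, the rational curves sweep over all parts of it at the same rate, and this rate is given by the Weil--Petersson metric.

The factor $\log g$ cannot be seen on a single fiber, where $Z_\beta$ has degree of order $\sqrt g\,N(\beta)$. It has a Diophantine meaning. Let $H$ be an ample divisor on the threefold $X$ and let $F$ be a fiber. The \emph{normalized height} of an integral curve $R$ on the generic fiber is $(\overline R\cdot H^2)/\deg R$, where $\overline R$ is the closure of $R$ and $\deg R=\overline R\cdot H\cdot F$.

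\begin{cor}\label{height}
In the situation of Theorem \ref{curve}, weight each component of $Z_\beta$ by its coefficient times its degree. Then the average normalized height of these rational curves is asymptotic to
\[
\frac{\sqrt g\,(H^2\cdot F)}{2\pi\,(\beta\cdot H|_F)}\Bigl(\int_T\lambda\Bigr)\log g .
\]
In particular, the rational curves on the generic fiber have unbounded normalized height.
\end{cor}

These statements concern weighted averages over actual curves because of the next theorem. For primitive classes it follows by specialization from Picard number one. For the classes $mL$ it needs a proof, since multiple covers occur and the rational curves are not known to be nodal.

\begin{thm}\label{effective}
Let $S$ be a projective K3 surface and $\beta\neq 0$ an effective class. Every connected component of $\Mbar_0(S,\beta)$ contributes a nonnegative number to $N(\beta)$. Consequently $Z_\beta$ is effective.
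\end{thm}

\begin{remark}
Every complex projective K3 surface contains infinitely many rational curves \cite{CGL22}. Chen and Lewis \cite{CL13} proved that they are dense in the classical topology on a K3 surface which is general in the sense of Baire. We know of no earlier equidistribution theorem for these curves. Pandharipande and Yin \cite{PY20} used the WDVV relation to compare the class of $D_\beta$ with Noether--Lefschetz divisors, and Proposition \ref{identity} below is a refinement of a relation of that kind to currents. Proposition \ref{NL} is a weighted form of the equidistribution of Noether--Lefschetz points proved by Tayou \cite{Tay20}. Our theorems are statements on the total space. They do not identify the limit of the normalized curves $Z_\beta$ on one fixed surface.
\end{remark}

The proof runs as follows. At a point where the Picard number jumps, a rational curve can break into two curves whose classes have transcendental parts $\pm\gamma$. We show that the distribution of $D_\beta$ is governed by the tensors $\gamma\otimes\gamma$ attached to these degenerations, and \eqref{YZ} counts the degenerations. Those in which the smaller piece has degree between $K$ and $2K$ contribute an amount independent of $K$, because the weight $12$ of the discriminant form exactly balances the rank $22$ of the K3 lattice. Summing over the scales $K$ gives the logarithm. The logarithm forces every limit of $D_\beta$ to come from the base, and Hodge theory identifies it.

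Section 2 treats stable maps to open symplectic surfaces and proves Theorem \ref{effective}. Section 3 expresses $D_\beta$ in terms of degenerations, and Section 4 finds the distribution of the degenerations. In Section 5 we prove Theorems \ref{curve} and \ref{universal} and Corollary \ref{height}, and we end with three examples.

\section{Stable maps to symplectic surfaces}

We use virtual classes of stable maps to complex manifolds and to smooth families of them. They are compatible with base change and satisfy the splitting axiom. See \cite{Beh97}, and \cite{Par23} for targets which are analytic and not compact.

Let $U$ be a complex surface, not necessarily compact, with a holomorphic symplectic form $\omega$. A \emph{cluster} is a compact connected component $K$ of the space of nonconstant genus zero stable maps to $U$. Rational curves do not move in $U$, since $\omega$ pulls back to zero on a family of rational curves over a disc. So all maps in $K$ have the same image cycle $C(K)=\sum d_iR_i$. Put $\ell(K)=\sum d_i$.

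We can deform a neighborhood of $C(K)$ by \emph{regluing}. Choose a point of $R_i$ at which the support of $C(K)$ is smooth, and coordinates there with $R_i=\{y=0\}$ and $\omega=dx\wedge dy$. Cut a thin neighborhood of the curve along $|x|=\epsilon$, and glue it back by
\begin{equation}\label{reglue}
(x,y)\longmapsto(x,\,y+\psi(x)),\qquad \psi\in x^{-1}\bbc[x^{-1}]\ \text{ small}.
\end{equation}
The result is again symplectic. By Stokes' theorem the period of $\omega$ on $[R_i]$ becomes $\pm2\pi i\operatorname{Res}\psi$, and the other periods do not change.

Let $(U_s,\omega_s)_{s\in P}$ be any deformation of a neighborhood of $C(K)$ over a ball, such that $p(s)=\int_{[C(K)]}\omega_s$ has nonzero differential at $0$. Stable maps near $K$ exist only over $P_0=\{p=0\}$. For small $s\in P_0$ they form finitely many clusters $K_{s,j}$, by Gromov compactness. Take a small disc through $s$ transverse to $P_0$. The total space over this disc is a threefold with trivial canonical bundle, and $\coprod_j K_{s,j}$ is an open and compact part of its space of stable maps. By deformation invariance, its virtual degree depends neither on $s$ nor on the disc. Any deformation can be enlarged by adding the parameters \eqref{reglue}, so the degree does not depend on the deformation either. We call it $d(K)$. By construction,
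\begin{equation}\label{conserve}
d(K)=\sum_j d(K_{s,j}).
\end{equation}
For a K3 surface, $d(K)$ is the degree of the reduced virtual class on $K$ \cite[\S2]{MP13}. Hence $N(\beta)=\sum_K d(K)$ and $Z_\beta=\sum_K d(K)\,C(K)$.

In the following proof, the passage to a covering space is borrowed from \cite{BL00}. The use of regluing to obtain transversality is in the spirit of \cite{Par23}.

\begin{proof}[Proof of Theorem \ref{effective}]
We show by induction on $\ell(K)$ that $d(K)\geq0$ for every cluster in every symplectic surface.

Shrink $U$ so that it retracts onto the support of $C(K)$, and let $\widetilde U$ be its universal cover. Genus zero stable maps lift to $\widetilde U$. A connected family of lifts has a fixed compact image, so its stabilizer in the free group $\pi_1(U)$ is trivial. Therefore $K$ lifts isomorphically to a cluster in $\widetilde U$ with the same $d$ and $\ell$. In $\widetilde U$ the normalization of each component is injective. So we may assume that all the $R_i$ are unibranch. There are three cases.

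(a) \emph{There are at least two components.} Reglue along each $R_i$ with $\psi=s_i/x$, where $(s_i)$ is a general small solution of $\sum d_is_i=0$. A component of $C(K_{s,j})$ is close to a nonzero cycle $\sum e_iR_i$ with $0\leq e_i\leq d_i$. Its period vanishes, so $\sum e_is_i=0$, and $(e_i)$ is proportional to $(d_i)$. In particular $\sum e_i\geq2$. Hence $\ell(K_{s,j})\leq\ell(K)/2$, and we conclude by \eqref{conserve} and induction.

(b) \emph{$C(K)=mR$ with $R$ smooth.} In the threefold defining $d(K)$, the curve $R$ has normal bundle $\mathcal O(-1)^{\oplus2}$. So $d(K)=m^{-3}$ by the Aspinwall--Morrison formula \cite{Voi96}.

(c) \emph{$C(K)=mR$ with $R$ singular.} Let $f\colon\bbp^1\to U$ be the normalization and $N_f$ its normal sheaf, so that $\chi(N_f)=-1$. The first order obstruction to extending $f$ over the regluing \eqref{reglue} is the \v Cech class of $\psi\,\partial_y$ in $H^1(N_f)$. Principal parts at one point span this group. So we can choose a finite dimensional space $P$ of functions $\psi$, containing $x^{-1}$, which surjects onto $H^1(N_f)$.

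The space of pairs $(s,f')$, where $s\in P$ and $f'$ is a map to $U_s$ near $f$, is then smooth of dimension $\dim P-1$. It maps to the hyperplane $P_0$. Let $s\in P_0$ be a small regular value. Every $f'$ over $s$ has $H^0(N_{f'})=0$, so $N_{f'}$ has no torsion and $f'$ is an immersion.

Now consider a cluster $K'=K_{s,j}$. If $\ell(K')<m$, then $d(K')\geq0$ by induction. Otherwise $\ell(K')=m$, and every component of $C(K')$ is close to the cycle $R$, hence is immersed. On the universal cover of a neighborhood of $C(K')$ these components become smooth, so $d(K')\geq0$ by (a) or (b). We conclude by \eqref{conserve}.
\end{proof}

\section{Degenerations of rational curves}

In this section and the next, $\pi\colon X\to T$ and the sequence $\beta$ are as in Theorem \ref{curve}.

We first choose good models. It is enough to prove that every subsequence has a further subsequence with the stated limit. We may also make a finite base change and replace $X$ by a model dominating it, since convergence is preserved by pushing forward. After a base change, the geometric Picard lattice $\Lambda$ of the generic fiber is defined over $\bbc(T)$, and the local monodromies are trivial. By \cite{Kul77} and \cite{PP81}, we may assume that the generic fiber extends to a smooth proper family of K3 surfaces $Y\to T$, where $Y$ is an algebraic space. By \cite{SB83}, $Y$ can be chosen so that any one given ample class of the generic fiber is nef on all fibers.

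Let $V=\Lambda^\perp$ be the orthogonal complement in the local system of the $H^2(Y_t,\bbr)$. It is a polarized variation of Hodge structure of weight $2$ on all of $T$, independent of the choice of $Y$. We write $\gamma(\alpha)$ for the orthogonal projection of a class $\alpha$ to $V$.

\begin{lemma}\label{nef}
After passing to a subsequence, we can choose $Y$ so that every $\beta$ in the sequence is nef on every fiber.
\end{lemma}

\begin{proof}
The classes $\beta/\sqrt{\beta^2}$ lie in the interior of a compact convex subset $\mathcal K$ of the ample cone. Consider the pairs $(t,\delta)$, where $\delta$ is an integral $(1,1)$-class on $Y_t$ with $\delta^2=-2$ which is orthogonal to some point of $\mathcal K$. These classes are bounded, because $T$ and $\mathcal K$ are compact. They do not lie in $\Lambda$, so each has type $(1,1)$ only at isolated points. Hence there are finitely many pairs. Those $\delta$ which are not orthogonal to $\Lambda$ cut $\mathcal K$ into finitely many chambers. Pass to a subsequence in the closure of one chamber, and choose $Y$ so that a rational class inside this chamber is nef on all fibers. The whole chamber is then nonnegative on every $(-2)$-curve of every fiber.
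\end{proof}

By Chow's lemma and resolution of singularities, we may now assume that $X$ is obtained from $Y$ by blowing up smooth centers contained in fibers.

For every finite cover $\Gamma\to T$ by a smooth connected curve, we have
\begin{equation}\label{noinv}
H^0(\Gamma,V)=0,\qquad H^2(\Gamma,V)=0 .
\end{equation}
Indeed, the invariants form a constant rational Hodge substructure of $V_t$ by the theorem of the fixed part. For very general $t$ the rational Hodge structure underlying $V_t$ is irreducible, and $V$ is not constant. This gives the first equality, and the second is its dual.

We recall Deligne's Hodge theory with coefficients in a polarized variation $W$ on a compact K\"ahler manifold \cite[\S2]{Zuc79}. A form of type $(r,s)$ with values in $W^{p,q}$ is given total type $(p+r,q+s)$. The flat connection splits as $\nabla=D'+D''$, with $D'$ and $D''$ of types $(1,0)$ and $(0,1)$, and these operators satisfy the K\"ahler identities. Put
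\[
\dd=\frac{i}{2\pi}D'D''.
\]
Cohomology classes of pure type have closed representatives of that type. An exact current of type $(p,q)$ is $\dd$ of a current of type $(p-1,q-1)$. On a curve, $\dd$ acts on sections as a constant multiple of the Laplacian times the volume form, and its kernel consists of the flat sections.

Let $G\in V\otimes V$ be the flat tensor inverse to the intersection form.

\begin{lemma}\label{eta}
There is a unique class in $H^2(Y,V)$ whose restriction to each fiber is $G\in H^2(Y_t)\otimes V_t$. Its pullback to $X$ is represented by a closed $V$-valued $2$-form $\eta$ of total type $(2,2)$.
\end{lemma}

\begin{proof}
The first statement follows from the Leray spectral sequence and \eqref{noinv}. By the blow-up formula, the pullback is the only class in $H^2(X,V)$ which restricts to $G$ on a general fiber and has degree zero on all curves contracted by $X\to Y$. Its $(2,2)$-component has the same two properties.
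\end{proof}

We write $[\eta]$ also for the class on $Y$. For a curve $C$ in a fiber of $Y$, and for any fiber $F$ of $X$, we have
\begin{equation}\label{etaint}
\int_C[\eta]=\gamma([C]),\qquad \int_F\eta\otimes\eta=G .
\end{equation}
Here $\eta\otimes\eta$ is the exterior product, with values in $V\otimes V$.

Let $M$ be the proper stack of genus zero stable maps of class $\beta$ to the fibers of $Y\to T$. Its reduced virtual class $\zeta$ is a $1$-cycle with rational coefficients \cite[\S2]{MP13}. A \emph{splitting} is a pair $(t,\alpha)$, where $\alpha$ and $\alpha'=\beta-\alpha$ are effective classes on $Y_t$ and $\gamma(\alpha)\neq0$. For each $\beta$ there are finitely many splittings. Let $\ord_t(\alpha)$ be the order of vanishing at $t$ of the period $\alpha\cdot\omega$, where $\alpha$ is extended as a flat section. It is finite, because $\alpha\notin\Lambda$.

The stack of prestable genus zero curves with components labelled by classes in $H^2(Y_t,\bbz)$ is smooth. On it, the curves having a node which separates $\alpha$ from $\alpha'$ form a Cartier divisor. The preimage of this divisor in the universal curve is a sum of two Cartier divisors, given by the two sides of the node. We pull these divisors back, together with their line bundles. This gives $\Delta_{t,\alpha}$ on $M$, and $\cC_{t,\alpha}$, $\cC_{t,\alpha'}$ on its universal curve, all supported over $t$. The next lemma is the splitting formula for the reduced class, as used in \cite{PY20}.

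\begin{lemma}\label{split}
We have $\deg(\Delta_{t,\alpha}\cdot\zeta)=\ord_t(\alpha)\,(\alpha\cdot\alpha')\,N(\alpha)N(\alpha')$.
\end{lemma}

\begin{proof}
Let $\mathcal Y\to P$ be the Kuranishi family of $Y_t$. For a nonzero $(1,1)$-class $\xi$, let $P_\xi$ be the smooth divisor $\{\xi\cdot\omega=0\}$. The ordinary virtual class of stable maps of class $\xi$, relative to $P$, is the reduced class relative to $P_\xi$. With one marked point, it therefore pushes forward to a divisor in $\mathcal Y|_{P_\xi}$ whose class on the fibers is $N(\xi)\xi$.

Intersect the virtual class for $\beta$ with the divisor of curves that split as $\alpha+\alpha'$, and push forward to $P$. By the splitting axiom, the result is the image of the intersection in $\mathcal Y$ of the above cycles for $\xi=\alpha$ and $\xi=\alpha'$. Since $\alpha$ and $\alpha'$ are linearly independent, $P_\alpha$ and $P_{\alpha'}$ are transverse, and we obtain
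\[
(\alpha\cdot\alpha')\,N(\alpha)N(\alpha')\,[P_\alpha\cap P_{\alpha'}].
\]
Finally, $P_\alpha\cap P_{\alpha'}$ is the divisor of $\alpha\cdot\omega$ on $P_\beta$. Pulling back along the classifying map $(T,t)\to P_\beta$ gives the formula.
\end{proof}

Define a measure on $T$ with values in $V\otimes V$ by
\begin{equation}\label{nu}
\nu_\beta=\frac12\sum_{(t,\alpha)}\ord_t(\alpha)\,(\alpha\cdot\alpha')\,N(\alpha)N(\alpha')\;\gamma(\alpha)\otimes\gamma(\alpha)\;\delta_t ,
\end{equation}
where the sum runs over all splittings. Let $\cE$ be the space of distributional sections of the subbundle $V^{1,1}\otimes V^{1,1}$ of $V_\bbc\otimes V_\bbc$.

\begin{prop}\label{identity}
We have $\pi_*\bigl([D_\beta]\wedge(\eta\otimes\eta)\bigr)+\nu_\beta\in\dd\cE$.
\end{prop}

\begin{proof}
Write $\zeta$ as a rational combination of smooth projective curves $\Gamma\to M$. For one such curve, let $\cC\to\Gamma$ be the family of prestable curves, $f\colon\cC\to Y$ the map, and $p\colon\cC\to T$ the projection. Put
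\[
W=\sum_{(t,\alpha)}\gamma(\alpha)\,\cC_{t,\alpha},
\]
where we take one term from each pair $\{\alpha,\alpha'\}$.

We claim that $f^*[\eta]+[W]$ has degree zero on each component $C$ of each fiber of $\cC\to\Gamma$. A node on $C$ contributes $-1$ to the degree on $C$ of the side containing $C$, and $+1$ to that of the other side. Other nodes contribute nothing. As $\gamma(\alpha')=-\gamma(\alpha)$, it follows that $W\cdot C$ is the sum of the projections to $V$ of the classes of the subtrees attached to $C$. This sum is $-\gamma(f_*[C])$, since $\gamma(\beta)=0$. The claim follows from \eqref{etaint}.

The fibers of $\cC\to\Gamma$ have no first cohomology, so $f^*[\eta]+[W]$ is pulled back from $H^2(\Gamma,V)$. By \eqref{etaint} again, integrating $f^*[\eta]$ over $W$ gives the measure
\[
\nu_\Gamma=\sum_{(t,\alpha)}\deg(\Delta_{t,\alpha}|_\Gamma)\;\gamma(\alpha)\otimes\gamma(\alpha)\;\delta_t ,
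\]
with the same convention on the sum.

Suppose that $\Gamma$ lies over a point $t$. Then $f(\cC)$ is a curve, since $Y_t$ is not uniruled, and so $f^*[\eta]\otimes f^*[\eta]=0$. The product of $f^*[\eta]$ with a class from $\Gamma$ also vanishes, since $\gamma(\beta)=0$. Hence $[W]\otimes f^*[\eta]=0$, which says that $\nu_\Gamma=0$. Such a curve contributes nothing to $D_\beta$ either.

Suppose next that $\Gamma$ dominates $T$. Then $W$ is a divisor supported on finitely many fibers, and $f^*[\eta]+[W]=0$ by \eqref{noinv}. Let $\widetilde{\cC}$ be the disjoint union of resolutions of the components of $\cC$, chosen so that $f$ lifts to $\tilde f\colon\widetilde{\cC}\to X$. Let $\widetilde W$ be the pullback of $W$, and let $\tilde p\colon\widetilde{\cC}\to T$ be induced by $p$. The coefficients of $\widetilde W$ have type $(1,1)$, so $\tilde f^*\eta+[\widetilde W]$ is an exact current of total type $(2,2)$. Therefore it equals $\dd u$ for a distributional section $u$ of $V^{1,1}$. Put
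\[
E=\tilde p_*\bigl(u\otimes\tilde f^*\eta\bigr).
\]
Only the part of $\tilde f^*\eta$ of form type $(1,1)$ survives this push-forward, and this part has values in $V^{1,1}$. So $E\in\cE$. Since $D'\eta=D''\eta=0$, we have
\[
\dd E=\tilde p_*\tilde f^*(\eta\otimes\eta)+\nu_\Gamma .
\]

Now add these equalities with the coefficients of $\zeta$. The cycles $\tilde f_*[\widetilde{\cC}]$ add up to $D_\beta$, and the $\nu_\Gamma$ add up to $\nu_\beta$ by Lemma \ref{split}.
\end{proof}

Proposition \ref{identity} says much more than an equality of cohomology classes, because the potential is required to lie in $\cE$.

\begin{lemma}\label{rigid}
The space $\dd\cE$ is closed under weak limits of sequences. If $\sigma$ is a scalar $2$-current on $T$ with $\sigma G\in\dd\cE$, then $\sigma=0$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the finite dimensional space of flat sections of $V_\bbc\otimes V_\bbc$ of type $(2,2)$. If $E_j\in\cE$ and $\dd E_j$ converges, then Green's operator shows that $E_j$ converges modulo $\mathcal F$. The space $\cE+\mathcal F$ is closed, which gives the first statement.

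Suppose that $\sigma G=\dd E$ with $E\in\cE$. Contracting with the intersection form, we get $\sigma=\dd u$ for a scalar distribution $u$. Then $uG-E\in\mathcal F$. A flat section of pure type is parallel for the Chern connection of the Hodge bundles. The component of $uG-E$ in $V^{2,0}\otimes V^{0,2}$ is $u$ times that of $G$, which is itself parallel and nonzero. So $u$ is constant and $\sigma=0$.
\end{proof}

We need one explicit element of $\dd\cE$. Let $t$ be a local coordinate, $d^2t=\frac i2dt\wedge d\bar t$, and $\omega$ a holomorphic generator of $V^{2,0}$. Put $h=\omega\cdot\bar\omega$, and write
\[
\nabla_t\,\omega=(\partial_t\log h)\,\omega+\theta,\qquad\theta\in V^{1,1}.
\]
With $|\theta|^2=-\theta\cdot\bar\theta$, we have $\lambda=|\theta|^2d^2t/\pi h$. Let $Q=\sum e_i\otimes e_i$, where the $e_i$ form a basis of $V^{1,1}_\bbr$ with $e_i\cdot e_j=-\delta_{ij}$. Define a smooth $2$-form on $T$ with values in $V\otimes V$ by
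\[
\Xi=\bigl(|\theta|^2Q+\theta\otimes\bar\theta+\bar\theta\otimes\theta\bigr)\frac{d^2t}{\pi h}.
\]

\begin{lemma}\label{Xi}
We have $\Xi+\lambda G=-\dd Q\in\dd\cE$.
\end{lemma}

\begin{proof}
We have $Q+G=(\omega\otimes\bar\omega+\bar\omega\otimes\omega)/h$, and therefore
\[
D''Q=(\theta\otimes\bar\omega+\bar\omega\otimes\theta)\,\frac{dt}{h}.
\]
Moreover $\nabla_{\bar t}\,\theta=(|\theta|^2/h)\,\omega$ and $\nabla_{\bar t}(\bar\omega/h)=\bar\theta/h$. Hence
\[
D'D''Q=\nabla D''Q=\bigl(|\theta|^2(Q+G)+\theta\otimes\bar\theta+\bar\theta\otimes\theta\bigr)\frac{d\bar t\wedge dt}{h},
\]
and it remains to multiply by $i/2\pi$.
\end{proof}

\section{Noether--Lefschetz points}

The measure $\nu_\beta$ is supported on points where the Picard number jumps. Its definition involves a sum over all norms of $\gamma(\alpha)$, so its asymptotics can be found by counting lattice points.

\begin{prop}\label{NL}
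We have $\nu_\beta/a(\beta)\to\Xi$ weakly on $T$.
\end{prop}

\begin{proof}
Let $\psi$ be a continuous section of $(V\otimes V)^\vee$ with compact support in a coordinate disc. Over this disc, identify all the $H^2(Y_t,\bbz)$ with one unimodular lattice $\mathsf H$ of rank $22$, and fix a Euclidean norm $\|\cdot\|$ on $\mathsf H_\bbr$. On nondegenerate subspaces we use the Lebesgue measure defined by the intersection form, so that $\mathsf H$ has covolume $1$.

Put $n=\sqrt{\beta^2}$ and $e=\beta/n$. We may assume that $e$ converges. Write $\alpha\in\mathsf H$ as $\alpha=ke+v$ with $v\cdot e=0$, and put $r^2=-v^2$. Then
\[
\alpha^2=k^2-r^2,\qquad \alpha'^2=(n-k)^2-r^2,\qquad \alpha\cdot\alpha'=k(n-k)+r^2 .
\]
Below, $C$ denotes constants independent of $\alpha$ and $\beta$.

If $\alpha$ has type $(1,1)$ at a point of the support of $\psi$, then $\|v\|\leq Cr$ by the Hodge index theorem. The periods $\gamma\cdot\omega(t)$, for $\gamma\in V$, form a finite dimensional space of holomorphic functions. So those which are not identically zero have a bounded number of zeros on the support of $\psi$. For such $\gamma$ put
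\[
\Psi(\gamma)=\sum_{t}\ord_t(\gamma\cdot\omega)\,\langle\psi(t),\gamma\otimes\gamma\rangle ,
\]
and put $\Psi(\gamma)=0$ otherwise. This function is homogeneous of degree $2$, bounded by $C\|\gamma\|^2$, and continuous outside a proper linear subspace. Finally, let
\[
w(\alpha)=(\alpha\cdot\alpha')\,N(\alpha)N(\alpha')/N(\beta).
\]
Every splitting has $0\leq k\leq n$ by Lemma \ref{nef}. By symmetry, we can drop the factor $\frac12$ in \eqref{nu} and restrict to $k\leq n/2$, counting the terms with $k=n/2$ with weight $\frac12$. The contribution of $\alpha$ to $\langle\psi,\nu_\beta\rangle/N(\beta)$ is at most $C|w(\alpha)|r^2$ in absolute value. If $\alpha^2\geq0$ and $0<k<n/2$, then $\alpha$ and $\alpha'$ are effective wherever they have type $(1,1)$, and the contribution is exactly $w(\alpha)\Psi(\gamma(\alpha))$.

By \cite{RZ38}, we have $c(h)\sim 2^{-1/2}h^{-27/4}\exp(4\pi\sqrt h)$. So \eqref{YZ} gives
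\begin{equation}\label{asym}
N(\alpha)\sim C_0\,|\alpha|^{-27/2}\exp(A|\alpha|),\qquad C_0=2^{25/4},\quad A=2\sqrt2\,\pi,
\end{equation}
as $|\alpha|=\sqrt{\alpha^2}\to\infty$, uniformly in the divisibility of $\alpha$. If $\alpha^2\geq0$ and $k>0$, then $|\alpha|\leq k-r^2/2k$. Treating $r\leq k/2$ and $r>k/2$ separately, we deduce
\begin{equation}\label{upper}
N(\alpha)\leq C(1+k)^{-27/2}\exp\bigl(Ak-Ar^2/4k\bigr).
\end{equation}

\emph{Step 1: the classes with $\alpha^2<0$ contribute $O(n)$.} Here $N(\alpha)=0$ unless $\alpha=j\delta$ with $\delta^2=-2$ and $j\geq1$, in which case $N(\alpha)=j^{-3}$.

Suppose that also $\alpha'^2<0$, so that we may assume $\alpha'=j'\delta'$ with $\delta'^2=-2$. Since $\beta\cdot\delta'$ is a positive integer, we have $j'\leq n^2$, and so $r\leq Cn^2$. These terms add up to at most a polynomial in $n$ divided by $N(\beta)$, which tends to $0$.

Suppose that $\alpha'^2\geq0$. Put $k_0=\delta\cdot e\geq0$ and $r_0^2=k_0^2+2$. Applying \eqref{upper} to $\alpha'$, we get
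\[
|w(j\delta)|\,r^2\leq C\bigl(nk_0r_0^2+jr_0^4\bigr)\exp\bigl(-Ajk_0-Aj^2/2n\bigr).
\]
The sum over $j$ is at most $Cn\,r_0^4\exp(-Ak_0/2)$. As $\|\delta\|\leq Cr_0$, the sum over $\delta$ is $O(n)$.

\emph{Step 2: each dyadic range contributes $O(n)$.} Let $\alpha^2\geq0$, so that $\alpha'^2\geq0$ as well. By \eqref{upper},
\begin{equation}\label{dom}
0\leq w(\alpha)\leq Cn\,(1+k)^{-25/2}\exp\bigl(-Ar^2/4k\bigr).
\end{equation}
The number of terms with $k<1$ is bounded. The vector $v$ ranges over a space of dimension $21$. So for $K\geq1$, the terms with $K\leq k<2K$ contribute at most
\[
Cn\,K^{-25/2}\cdot K\cdot K^{21/2}\cdot K=Cn .
\]
Here the last three factors come from the range of $k$, the range of $v$, and $r^2$.

\emph{Step 3: the asymptotics of a dyadic range.} Let $K\to\infty$ and $n/K\to\infty$. For $K\leq k<2K$ and $r^2/K$ bounded, \eqref{asym} gives
\[
w(\alpha)\sim C_0\,n\,k^{-25/2}\exp\bigl(-Ar^2/2k\bigr).
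\]
In the coordinates $(k/K,v/\sqrt K)$, the lattice $\mathsf H$ has a fundamental domain whose diameter tends to $0$. Our sum is therefore a Riemann sum for a function which is continuous almost everywhere, and \eqref{dom} controls the tails. So the contribution of the range is
\begin{equation}\label{riemann}
C_0\,n\int_K^{2K}k^{-25/2}\,I(k/A)\,dk+o(n),
\end{equation}
where
\[
I(s)=\int_{e^\perp}\exp(v^2/2s)\,\Psi(\gamma(v))\,dv .
\]

We compute $I(s)$ by the coarea formula. For fixed $t$, the map $v\mapsto v\cdot\omega(t)$ from $e^\perp$ to $\bbc$ has a negative definite kernel $\Pi_t$ of dimension $19$. On the orthogonal complement of $\Pi_t$ it multiplies areas by $h/2$. For $v\in\Pi_t$, the derivative of $v\cdot\omega$ at $t$ is $v\cdot\theta$. Hence
\[
I(s)=\int\frac{2\,d^2t}{h}\int_{\Pi_t}\exp(v^2/2s)\,|v\cdot\theta|^2\,\langle\psi(t),\gamma(v)\otimes\gamma(v)\rangle\,dv .
\]
The inner integral is a fourth moment of a Gaussian measure. It equals
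\[
(2\pi s)^{19/2}\,s^2\,\bigl\langle\psi(t),\,|\theta|^2Q+\theta\otimes\bar\theta+\bar\theta\otimes\theta\bigr\rangle .
\]
Thus $I(s)=(2\pi)^{21/2}s^{23/2}\langle\psi,\Xi\rangle$, and the integrand in \eqref{riemann} is a multiple of $dk/k$. Since $C_0(2\pi)^{21/2}A^{-23/2}=1/(\sqrt2\,\pi)$, the range $K\leq k<2K$ contributes
\[
\frac{n\log2}{\sqrt2\,\pi}\,\langle\psi,\Xi\rangle+o(n).
\]

There are $\log_2n+O(1)$ dyadic ranges. For any fixed $K_0$, only a bounded number of them fail to satisfy $K_0\leq K\leq n/K_0$, and Step 2 applies to these. We conclude that
\[
\frac{\langle\psi,\nu_\beta\rangle}{N(\beta)}=\frac{n\log n}{\sqrt2\,\pi}\,\langle\psi,\Xi\rangle+o(n\log n).
\]
Since $n^2=2g-2$, the factor $n\log n/(\sqrt2\,\pi)$ is asymptotic to $\sqrt g\log g/2\pi$.
\end{proof}

\section{Rational curves on families of surfaces}

We will use the following fact twice. Let $\pi$ be a proper holomorphic submersion with connected fibers, and let $\Theta$ be a closed positive $(1,1)$-current on the total space whose product with the pullback of a volume form of the base is zero. Then $\Theta$ is pulled back from the base. Indeed, in local product coordinates the coefficients of $\Theta$ with two fiber indices vanish. The mixed coefficients then vanish by positivity, and the remaining ones are constant along the fibers because $\Theta$ is closed.

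\begin{proof}[Proof of Theorem \ref{curve}]
We use the models of Section 3. Let $H$ be a very ample divisor on $X$, and put
\[
m(\beta)=\max\{a(\beta),\,D_\beta\cdot H^2\}.
\]
The divisor $D_\beta$ is effective by Theorem \ref{effective}. So after passing to a subsequence, $[D_\beta]/m(\beta)$ converges to a closed positive current $\Theta$, and $a(\beta)/m(\beta)$ converges to some $\kappa\in[0,1]$.

We first show that $\Theta=\pi^*\mu$ for a measure $\mu$ on $T$. For a fiber $F$ we have
\begin{equation}\label{small}
D_\beta\cdot H\cdot F=N(\beta)\,(\beta\cdot H|_F)=o(a(\beta)).
\end{equation}
So over the locus of smooth fibers, $\Theta$ is the pullback of a finite measure $\mu_0$. The difference $\Theta-\pi^*\mu_0$ is closed, positive and supported on finitely many fibers. Hence it is a real combination $W$ of components of fibers. For each such component $F_i$ we have
\[
0\leq D_\beta\cdot H\cdot F_i\leq D_\beta\cdot H\cdot F,
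\]
because $D_\beta$ is effective and has no vertical components. So $W\cdot H\cdot F_i=0$ for all $i$, by \eqref{small}. By Zariski's lemma on a general surface in $|H|$, the divisor $W$ is a combination of whole fibers. This proves that $\Theta=\pi^*\mu$.

Now divide the relation of Proposition \ref{identity} by $m(\beta)$ and take the limit. By \eqref{etaint}, Proposition \ref{NL} and the first part of Lemma \ref{rigid},
\[
\mu G+\kappa\,\Xi\in\dd\cE .
\]
By Lemma \ref{Xi}, this says that $(\mu-\kappa\lambda)G\in\dd\cE$. The second part of Lemma \ref{rigid} gives $\mu=\kappa\lambda$.

If $\kappa=0$, then $m(\beta)=D_\beta\cdot H^2$ for almost all terms. In that case $\Theta\cdot H^2=1$, although $\mu=0$. This is impossible, so $\kappa>0$, and $[D_\beta]/a(\beta)$ converges to $\Theta/\kappa=\pi^*\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{height}]
The average is $(D_\beta\cdot H^2)/(D_\beta\cdot H\cdot F)$. The denominator is given by \eqref{small}. By Theorem \ref{curve}, the numerator is asymptotic to $a(\beta)(H^2\cdot F)\int_T\lambda$. The weights are nonnegative by Theorem \ref{effective}, and $\int_T\lambda>0$, so the heights are unbounded.
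\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Let $b=\dim B$. Take the closure of the image of $B$ in the Baily--Borel compactification, and let $\overline B$ be its normalization in $\bbc(B)$. By Zariski's main theorem, $B$ is open in $\overline B$. Embed $\overline B$ in a projective space, and let $\tau$ be the Fubini--Study form. Choose a smooth projective compactification $\overline X\to\overline B$ of $X\to B$, with a K\"ahler form $H$ in an ample class.

Let $T\subset\overline B$ be a very general curve cut out by $b-1$ hyperplanes. Both $T$ and its preimage in $\overline X$ are smooth. The Baily--Borel boundary has dimension at most $1$ and $b\geq3$, so $T$ avoids it. Hence the local monodromies on $T$ have finite order, and Theorem \ref{curve} applies to the family over $T$. Moreover, each $D_\beta$ in the sequence restricts to the corresponding divisor of this family. It follows that
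\[
\int_{D_\beta}H^2\wedge\pi^*\tau^{b-1}=O(a(\beta)),\qquad\int_{D_\beta}H\wedge\pi^*\tau^{b}=o(a(\beta)),
\]
where the second estimate is \eqref{small}. The form $H^2\wedge\pi^*\tau^{b-1}$ is strictly positive on $X$. So the positive currents $[D_\beta]/a(\beta)$ have locally bounded mass on $X$. By the second estimate, every limit has the form $\pi^*\mu$ for a closed positive $(1,1)$-current $\mu$ on $B$. We must show that $\mu=\lambda$.

Along the subsequence in question, $\mu$ is the limit of the closed positive currents
\[
\mu_\beta=\frac{\pi_*([D_\beta]\wedge H^2)}{a(\beta)\,(H^2\cdot F)} .
\]
We can choose local plurisubharmonic potentials of $\mu_\beta$ which converge in $L^1_{\rm loc}$ to local potentials of $\mu$. By Fubini's theorem, a subsequence of these converges in $L^1_{\rm loc}$ on almost every curve $T$. On the other hand, $\mu_\beta|_T\to\lambda|_T$ on $T\cap B$ by Theorem \ref{curve}. So the local potentials of $\mu-\lambda$ are harmonic on almost every $T$. Near any point of $B$, these curves form holomorphic foliations in all directions. By Fubini's theorem again, $\mu-\lambda$ vanishes along the leaves of almost all of these foliations. A Hermitian form vanishing in a dense set of directions is zero, so $\mu=\lambda$.
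\end{proof}

{\bf Example 1 (A pencil of quartics).} Take a general pencil of quartic surfaces in $\bbp^3$, with total space $X\subset\bbp^3\times\bbp^1$. The local monodromies are reflections, and $\int\lambda=1$. Let $L=\mathcal O(1)$, so that $mL$ has genus $g=2m^2+1$. The rational curves in $|mL|$ on the members of the pencil sweep out a surface $\Sigma_m\subset\bbp^3$, which we count with the multiplicities of $D_{mL}$. Theorem \ref{curve} gives
\[
\deg\Sigma_m\sim\frac{4\sqrt2}{\pi}\,N(mL)\,m\log m,\qquad
\frac{[\Sigma_m]}{\deg\Sigma_m}\longrightarrow\frac14\int_{\bbp^1}[X_t]\,\lambda(t).
\]
So these uniruled surfaces converge to an average of the quartics themselves.

\medskip
{\bf Example 2 (Quartics through a point).} Fix $x\in\bbp^3$, and let $B$ be the space of smooth quartics through $x$. Those for which $x$ lies on $Z_{mL}$ form a divisor $B_m\subset B$, namely the pullback of $D_{mL}$ by the section $x$. Locally, the map from $B$ to the universal K3 surface of degree $4$ is a submersion, and convergence of currents is preserved by pulling back along a submersion. So Theorem \ref{universal} gives
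\[
\frac{[B_m]}{N(mL)\,m\log m}\longrightarrow\frac{\sqrt2}{\pi}\,\lambda .
\]
In other words, the quartics on which a given point lies on a rational curve are equidistributed with respect to the Weil--Petersson form.

\medskip
{\bf Example 3 (Finite group actions).} Let a finite group act on the fibers of a family as in Theorem \ref{universal}. One can take the $11$-dimensional families of projective K3 surfaces with a symplectic involution, or more generally any family of projective K3 surfaces with a finite group action and at least three moduli. For an invariant ample class $\beta$, the divisor $D_\beta$ is invariant, and it is swept out by the orbits of rational curves in $|\beta|$. When the members of $|\beta|$ are integral, these orbits enter the representation computed in \cite{Zha21}. Theorem \ref{universal} shows that along any admissible sequence of invariant classes they equidistribute to $\pi^*\lambda$. The normalizing factor $a(\beta)$ depends neither on the group nor on the Picard lattice.

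\end{document}
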